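\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\fp}{\mathfrak{p}}

\begin{document}

\title[Unconditional prime races with many contestants]{Unconditional prime races with many contestants over large finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the race between the $M=p^d-1$ reduced classes modulo an irreducible polynomial $m\in\F_p[T]$ of fixed degree $d\geq 8$, where $p$ is a large prime. No unproved hypothesis is used.

For almost all $m$, we show that every class is strictly ahead of all the others for a positive proportion of the time, and that any list of at most $M^c$ classes occupies the first places, in any prescribed order. If $d$ is prime we also obtain asymptotic formulae for the densities, uniformly for every set of contestants. In particular, each class leads the complete race with density $(1+o(1))/M$.

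In place of the linear independence hypothesis we use $p$-adic information about the zeros of $L$-functions, together with a central limit theorem for orderings that has a small relative error.
\end{abstract}

\maketitle

\section{Introduction}

In the Shanks--R\'enyi race modulo $q$, each reduced residue class $a$ is a contestant whose score at time $x$ is $\pi(x;q,a)$. The subject is organised around three questions. The first two were asked by Knapowski and Tur\'an \cite{KT}, and the third was studied by Harper and Lamzouri \cite{HL}.
\begin{itemize}
\item[Q1.] Does every contestant lead infinitely often?
\item[Q2.] Does every ordering of a given set of contestants occur infinitely often?
\item[Q3.] For a large modulus, are the possible leaders, or lists of leaders, about equally frequent?
\end{itemize}

Rubinstein and Sarnak \cite{RS} answered Q1 and Q2 under the Generalized Riemann Hypothesis GRH and the hypothesis LI that the nonnegative ordinates of the zeros are linearly independent over $\Q$. Under the same hypotheses, Harper and Lamzouri \cite{HL} proved that each of $n=o(\varphi(q)^{1/32})$ contestants leads with logarithmic density $\sim 1/n$, and treated the first $k$ places for $k$ up to nearly $(\log q)/\log n$. Ford, Harper and Lamzouri \cite{FHL} found extreme biases among the full orderings when $n/\log q\to\infty$. A proof of GRH has recently been announced (see \cite{Liu}; we do not use it), but GRH alone is not known to settle any of the three questions. It does show that the class $1$ leads infinitely often, by work of Kaczorowski \cite{Ka}. The main problem is therefore to do without LI.

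The same problem arises for polynomials over a finite field, where GRH is Weil's theorem. Cha \cite{Cha} and Sedrati \cite{Se} developed the theory there under the analogue of LI. Some moduli really are exceptional, with complete biases or ties \cite{DM,BJLLS}. Kowalski \cite{Ko} and Cha, Fiorilli and Jouve \cite{CFJ} proved generic independence of zeros in families of curves, and Bailleul, Devin, Keliher and Li \cite{BDKL} showed that exceptional biases are rare in the race between all squares and all non-squares. A race between individual classes is harder, because it involves all the characters at once. For the related race between short intervals, Perret-Gentil \cite{PG} obtained independence for most sets of characters whose size is less than logarithmic in the number of characters. This is too few to determine which orderings occur.

We answer Q1 and Q3 for the complete race, and Q2 for a power of the number of classes, for almost all irreducible moduli over a large prime field, with the restrictions on the degree stated below. Let $m\in\F_p[T]$ be monic and irreducible of degree $d$, and put $M=p^d-1$. Let $\pi(N;m,a)$ count the monic irreducible polynomials of degree at most $N$ that are congruent to $a$ modulo $m$. For distinct reduced classes $a_1,\dots,a_n$ and $1\leq k\leq n$, let $\delta_k(m;a_1,\dots,a_n)$ be the natural density of the set of positive integers $N$ such that
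$$\pi(N;m,a_1)>\cdots>\pi(N;m,a_k)>\max_{k<l\leq n}\pi(N;m,a_l).$$
The last inequality is omitted if $k=n$.

\begin{thm}\label{Occur}
Fix $d\geq 8$. There is $c=c(d)>0$ such that, for every large prime $p$, all but a proportion at most $M^{-c}$ of the monic irreducible $m\in\F_p[T]$ of degree $d$ have the following property. For all $2\leq n\leq M$, all $1\leq k\leq\min(n,M^c)$ and all distinct reduced classes $a_1,\dots,a_n$, the density $\delta_k(m;a_1,\dots,a_n)$ exists and is positive.
\end{thm}

The case $k=1$, $n=M$ says that every class leads the complete race. The case $k=n$ says that every race with at most $M^c$ contestants takes all its orderings. When the degree is prime we can evaluate the densities.

\begin{thm}\label{Fair}
Fix a prime $d\geq 11$. For the moduli in Theorem \ref{Occur}, and uniformly for all $n$, $k$ and $a_1,\dots,a_n$ as there,
$$\delta_k(m;a_1,\dots,a_n)=\frac{(n-k)!}{n!}\left(1+O(M^{-c})\right).$$
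\end{thm}

This is an unconditional counterpart of all three asymptotic formulae of \cite{HL}: for the full ordering, for the leader, and for the first $k$ places. It has no restriction on $n$. Over the integers the same statement is false under GRH and LI, already for $k=2$ \cite{HL}, because of correlations of size $1/\log q$. The correlations in our setting are bounded by a negative power of $M$.

These theorems fall short of the full Shanks--R\'enyi conjecture. We do not obtain all $M!$ orderings of the complete race, we do not treat fixed $p$ and growing $d$, and we prove nothing new about rational primes.

The probabilities in Theorem \ref{Fair} can be smaller than every fixed power of $1/M$, so the usual normal approximations, with additive errors, do not suffice. We use the following general result.

\begin{thm}\label{Prob}
Let $n\geq2$, $1\leq k\leq n$ and $0<\varepsilon\leq 1/2$. Put $\Lambda=k\log n+\log(1/\varepsilon)$, and suppose that $\varepsilon^{1/4}\Lambda^3\leq 1$. Let $S=\sum_B\xi^B$ be a finite sum of independent mean zero random vectors in $\R^n$ such that
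$$\|\xi^B\|_\infty\leq\varepsilon,\qquad \sum_B\max_a\E(\xi^B_a)^2\leq 2,\qquad |\E S_aS_b-\one_{a=b}|\leq\varepsilon$$
for all $B,a,b$. Then for $|\eta'|\leq2\varepsilon$, with an absolute implied constant,
$$\p\big(S_l>S_a+\eta'\text{ whenever }l\leq k,\ l<a\leq n\big)=\frac{(n-k)!}{n!}\left(1+O(\varepsilon^{1/4}\Lambda^3)\right).$$
\end{thm}

\vspace{12pt}
We now describe the ideas behind the proofs. One cannot proceed by proving LI. Indeed, the Gauss sums of $\chi$ and $\chi^p$ are equal, which forces a relation between the zeros of their $L$-functions (see \eqref{top}). We show instead that almost all the characters fall into small blocks whose contributions are conditionally independent.

The $L$-functions of the characters of a given order are Galois conjugates, so we may study whichever is most convenient. For a small negative power of the Teichm\"uller character, a formula of Carlitz gives the reduction modulo $p$ explicitly. We deduce that the Galois group is the full symmetric group and that a prime above $p$ is inert in the field generated by one zero. Any other $L$-function with the same splitting field then has zeros of equal valuation. By Stickelberger's theorem this is a strong condition on its character, and an exponential sum estimate of Bourgain shows that few characters satisfy it. The blocks are the sets of characters with a common splitting field.

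The remaining characters are few, and for Theorem \ref{Occur} a trivial bound is enough. For Theorem \ref{Fair} we need square root cancellation among them. We obtain it by showing, again from valuations, that each of their zeros has many multiplicatively independent conjugates.

Several of these tools have a history. Galois groups were used to study relations among zeros by Kowalski \cite{Ko}, following Girstmair. Valuations were used for that purpose by Lenstra, Zarhin and others (see \cite{DKZ}), and the reduction of $L$-functions modulo $p$ comes from the work of Goss \cite{Go}. The proof of Theorem \ref{Prob} combines the smoothing and interpolation of \cite{Ch,CCK} with the Plackett--Luce model of random rankings.

\vspace{12pt}
Section \ref{setup} introduces the random variables attached to a race, and Section \ref{indep} decomposes them into blocks. Theorems \ref{Prob}, \ref{Occur} and \ref{Fair} are proved in Sections \ref{probsec}, \ref{occursec} and \ref{fairsec} respectively. The appendix proves a lemma of Chebotarev type.

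Outside Section \ref{probsec}, the degree $d\geq8$ is fixed and implied constants may depend on it. Unless otherwise stated, $o(1)$ refers to $p\to\infty$. We write $e(x)=e^{2\pi ix}$, $\{x\}$ for the fractional part and $\|x\|$ for the distance to the nearest integer. We often use the fact that $M$ has $p^{o(1)}$ divisors.

\section{Densities of polynomial prime races and corresponding random variables}\label{setup}

Let $\theta\in\F=\F_{p^d}$ be a root of $m$. The map $f\mapsto f(\theta)$ identifies the reduced classes with $\F^\times$. A character $\chi$ is \emph{even} if it is trivial on $\F_p^\times$, and \emph{odd} otherwise. For $\chi\neq1$, the series $L(u,\chi)=\sum_{f\text{ monic}}\chi(f)u^{\deg f}$ is a polynomial of degree $d-1$. By Weil's theorem its inverse roots have modulus $\sqrt p$, apart from one inverse root $1$ when $\chi$ is even (see \cite{Ro}). Let $Z(\chi)$ be the multiset of inverse roots of modulus $\sqrt p$. We call them the zeros.

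Let $\rho(a)\in\{0,2\}$ be the number of square roots of $a$. By the explicit formula, the number of monic irreducibles of degree exactly $N$ in the class $a$ is
$$\frac1{MN}\Big(p^N-\sum_{\chi\neq1}\bar\chi(a)\sum_{\alpha\in Z(\chi)}\alpha^N-\rho(a)\one_{2\mid N}p^{N/2}+O_m(p^{N/3})\Big).$$
Put $w(\alpha)=\alpha/(\alpha-1)$ and $V=\sqrt{(d-1)M}$. Let $\Gamma$ be the subgroup of the unit circle generated by $-1$ and all the numbers $\alpha/\sqrt p$. We regard $\Gamma$ as discrete, and give its dual group $G$ the Haar probability measure. For $g\in G$ define the real number
\begin{equation}\label{model}
\begin{aligned}
X_a(g)={}&-\frac1V\sum_{\chi\neq1}\bar\chi(a)\sum_{\alpha\in Z(\chi)}w(\alpha)g(\alpha/\sqrt p)\\
&-\frac{\rho(a)}{2V}\big(w(\sqrt p)+w(-\sqrt p)g(-1)\big).
\end{aligned}
\end{equation}
Let $g_N(\gamma)=\gamma^N$. Since $\sum_{l\leq N}\alpha^l/l\sim w(\alpha)\alpha^N/N$ for $|\alpha|>1$, we have
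$$\frac{N}{Vp^{N/2}}\Big(M\pi(N;m,a)-\sum_{l\leq N}\frac{p^l}l\Big)=X_a(g_N)+o(1)\qquad(N\to\infty).$$
The points $g_N$ are equidistributed in $G$ by Weyl's criterion. Hence, provided that $\p(X_a=X_b)=0$ for all $a\neq b$, the densities exist and
\begin{equation}\label{density}
\delta_k(m;a_1,\dots,a_n)=\p\Big(X_{a_1}>\cdots>X_{a_k}>\max_{k<l\leq n}X_{a_l}\Big).
\end{equation}

We next record the $p$-adic facts that we need. Fix a valuation $v$ of $\overline\Q\subset\mathbb C$ with $v(p)=1$. It determines an unramified prime $\fp$ of $K=\Q(e(1/M))$, whose residue field we identify with $\F$. Let $\omega:\F^\times\to K^\times$ be the Teichm\"uller character. For nonzero $j\in\Z/M\Z$ put $\chi_j=\omega^{-j}$ and $L_j(u)=L(u,\chi_j)\in K[u]$. Thus $\chi_j$ is even exactly when $p-1\mid j$. If $(t,M)=1$, the automorphism $\sigma_t:e(1/M)\mapsto e(t/M)$ of $K$ takes $L_j$ to $L_{tj}$.

The zeros are algebraic integers, and $\alpha\mapsto p/\alpha$ takes $Z(\chi_j)$ to $Z(\chi_{-j})$. So $0\leq v(\alpha)\leq1$. Put
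$$s(j)=\sum_{\alpha\in Z(\chi_j)}v(\alpha),\qquad P_j(u;x_0,\dots,x_{d-1})=\sum_{l=0}^{d-1}u^l\prod_{r=1}^{l}(x_0-x_r)^{-j}.$$

\begin{lem}\label{padic}
For every nonzero $j\in\Z/M\Z$,
\begin{equation}\label{stick}
s(j)=\Big\lceil\sum_{r=0}^{d-1}\{p^rj/M\}\Big\rceil-1.
\end{equation}
If $1\leq j<p$, the reduction of $L_j$ modulo $\fp$ is
$$P_j^\theta(u):=P_j(u;\theta,\theta^p,\dots,\theta^{p^{d-1}}).$$
\end{lem}

\begin{proof}
The monic polynomials of degree $d-1$ correspond to the $x\in\F$ with $\operatorname{Tr}(x/m'(\theta))=1$. Write $\tau$ for Gauss sums, and group the terms of $\tau(\chi)$ according to their trace. This shows that the leading coefficient of $L(u,\chi)$ is
\begin{equation}\label{top}
\chi(m'(\theta))\sum_{\operatorname{Tr}z=1}\chi(z)=\chi(m'(\theta))\cdot
\begin{cases}\tau(\chi)/\tau(\chi|_{\F_p^\times})&\text{if $\chi$ is odd,}\\ -\tau(\chi)/p&\text{if $\chi$ is even.}\end{cases}
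\end{equation}
Stickelberger's theorem \cite[Proposition 6.13]{Wa} gives $v(\tau(\chi_j))=\sum_r\{p^rj/M\}$ and, for odd $\chi_j$, also $v(\tau(\chi_j|_{\F_p^\times}))=\{j/(p-1)\}$. As $\sum_rp^rj/M=j/(p-1)$, this proves \eqref{stick}.

The second assertion follows on putting $T=\theta$ in Carlitz's identity \cite[Section 5.6]{Th}
\[\sum_{f\text{ monic},\ \deg f=l}f^{-j}=\prod_{r=1}^l(T-T^{p^r})^{-j}\qquad(1\leq j\leq p).\qedhere\]
\end{proof}

\section{An independence result for the zeros}\label{indep}

\subsection{Typical moduli}
For a partition $\lambda$ of $d-1$, let $\kappa(\lambda)$ be the proportion of elements of $S_{d-1}$ with cycle type $\lambda$. A polynomial over $\F$ has \emph{type} $\lambda$ if it is squarefree and the degrees of its irreducible factors form the partition $\lambda$. The following lemma is proved in Appendix \ref{app}.

\begin{lem}\label{cheb}
There is $\eta=\eta(d)\in(0,1/10)$ with the following property. If $j,j'\leq p^{2\eta}$ are distinct positive integers, then the proportion of $\theta\in\F$ of degree $d$ for which $P_j^\theta$ and $P_{j'}^\theta$ have types $\lambda$ and $\lambda'$ is $\kappa(\lambda)\kappa(\lambda')+O(p^{-1/4})$.
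\end{lem}

From now on put
$$y=p^\eta,\qquad c=\eta/(100d),$$
so that $M^c\leq y^{1/100}$. Call $j\in\Z/M\Z$ \emph{good} if $(j,M)\leq y$. In that case $\chi_j$ is odd, and $j$ is a unit multiple of $(j,M)$. At most $My^{-1+o(1)}$ exponents are not good.

Call $m$ \emph{typical} if it has a root $\theta$ such that, for every divisor $\nu\leq y$ of $M$:
\begin{itemize}
\item[(T1)] for each $\lambda$ there is a prime $t\leq y$, not dividing $M$, such that $P^\theta_{t\nu}$ has type $\lambda$;
\item[(T2)] the element $\big((\theta-\theta^p)/(\theta-\theta^{p^2})\big)^\nu$ has degree $d$ over $\F_p$.
\end{itemize}

\begin{lem}\label{typical}
The proportion of $m$ that are not typical is at most $y^{-1+o(1)}$.
\end{lem}

\begin{proof}
It is enough to prove this bound for a random $\theta$ and a single $\nu$. There are $y^{1-o(1)}$ primes $t$ available in (T1). By Lemma \ref{cheb} and Chebyshev's inequality, (T1) fails with probability $\ll y^{-1+o(1)}+p^{-1/4}$.

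If (T2) fails then, for some $r\not\equiv0\pmod d$, the polynomial
$$\big((x_0-x_1)(x_r-x_{r+2})\big)^\nu-\big((x_r-x_{r+1})(x_0-x_2)\big)^\nu$$
vanishes at $x_l=\theta^{p^l}$, where indices are read modulo $d$. It is nonzero, since $x_0-x_1$ divides only its first term. The vector $(\theta^{p^l})_l$ is an invertible linear function of the coordinates of $\theta$ over $\F_p$. By the Schwartz--Zippel bound, (T2) fails with probability $O(y/p)$.
\end{proof}

For the rest of this section $m$ is typical, and $\theta$ is as in the definition.

\subsection{Splitting fields}
For good $j$, let $E_j$ be the splitting field of $L_j$ over $K$. A \emph{block} is the set of all good exponents with a given splitting field. Note that $j$ and $-j$ lie in the same block.

We use the following theorem of Bourgain \cite{Bo} (see also \cite[Theorem 3.1]{Un}). For every $\epsilon>0$ there is $\epsilon'>0$ such that, for every integer $Q\geq2$ and every subgroup $H\leq(\Z/Q\Z)^\times$ with $|H|\geq Q^\epsilon$,
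\begin{equation}\label{bourgain}
\max_{(a,Q)=1}\Big|\sum_{h\in H}e(ah/Q)\Big|\ll_\epsilon|H|Q^{-\epsilon'}.
\end{equation}

\begin{lem}\label{blocks}
For every good $j$, the Galois group of $L_j$ over $K$ is $S_{d-1}$. Every block has at most $p^{o(1)}$ elements.
\end{lem}

\begin{proof}
Let $\nu=(j,M)$ and $Q=M/\nu$. The polynomials $L_{t\nu}$ with $(t,M)=1$ are conjugate, so their Galois groups over $K$ are isomorphic as permutation groups. By (T1) and Lemma \ref{padic}, this group contains Frobenius elements of every cycle type. A subgroup of a finite group that meets every conjugacy class is the whole group. This proves the first assertion.

Any extension of $\sigma_t$ takes $E_j$ to $E_{tj}$. Hence
$$H=\{h\in(\Z/Q\Z)^\times:E_{h\nu}=E_\nu\}$$
is a subgroup, and a block has either $0$ or $|H|$ elements whose greatest common divisor with $M$ is $\nu$. It suffices to show that $|H|\leq p^{o(1)}$.

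Use (T1) to choose $t$ with $P^\theta_{t\nu}$ irreducible. Then $\fp$ is unramified in $E_{t\nu}$, and the Frobenius element at $v$ is a $(d-1)$-cycle on the zeros of $L_{t\nu}$. Let $h\in H$, so that $E_{ht\nu}=E_{t\nu}$. Since $d-1\geq7$, every automorphism of $S_{d-1}$ is inner. So the Frobenius element is also a $(d-1)$-cycle on the zeros of $L_{ht\nu}$. These zeros therefore have the same valuation, and it is an integer. Thus $s(ht\nu)\in\{0,d-1\}$, and \eqref{stick} gives
$$\sum_{r=0}^{d-1}\|p^rht/Q\|\leq1.$$
As $\cos2\pi x\geq1-2\pi\|x\|$, it follows that $\sum_r\cos(2\pi p^rht/Q)\geq d-2\pi>1$. Summing over $h$, we find $r$ with $|\sum_{h\in H}e(p^rth/Q)|\geq|H|/d$. Since $Q\geq M/y$, the result follows from \eqref{bourgain}.
\end{proof}

\subsection{Separating the characters}
Within a block we need to know only that no $L$-function is a rescaling of another.

\begin{lem}\label{rescale}
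If $j,j'$ are good and $L_{j'}(u)=L_j(\beta u)$ for some $\beta\in\overline\Q$, then $j'=j$ and $\beta=1$.
\end{lem}

\begin{proof}
After conjugating, we may assume that $j=\nu\leq y$ divides $M$. The linear coefficient of $L_\nu$ is nonzero by Lemma \ref{padic}, so $\beta\in K$. Applying $\sigma_t$ and comparing leading coefficients gives
$$s(tj')=s(t\nu)+(d-1)v(\sigma_t\beta),\qquad v(\sigma_t\beta)\in\Z.$$
Both values of $s$ lie in $[0,d-1]$. Hence
\begin{equation}\label{agree}
s(tj')=s(t\nu)\quad\text{unless}\quad s(t\nu)\in\{0,d-1\}.
\end{equation}

We compare two Fourier coefficients of these functions of $t$. Let $\E_t$ denote the mean over the units modulo $M$. If $a$ has additive order $b$ in $\Z/M\Z$, then
$$R(a):=\E_t\,e(ta/M)=\mu(b)/\varphi(b).$$
Let $z$ be any good exponent. For a fixed nonzero $(h_r)\in\Z^d$, the order of $z\sum_rh_rp^r$ is $\gg_h p/y$. So the vectors $(tp^rz/M)_{0\leq r<d}$ become equidistributed modulo $1$, uniformly in $z$. In particular, the exceptions in \eqref{agree} have proportion $2/d!+o(1)$.

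With $\psi(x)=\{x\}-1/2$, formula \eqref{stick} reads
$$s(tz)=\frac{d-1}2+\sum_{r=0}^{d-1}\psi(tp^rz/M)-\psi\big(tz/(p-1)\big).$$
Replace $\psi(x)$ by $-\sum_{0<|h|\leq H_0}e(hx)/(2\pi ih)$, where $H_0\geq2$ is large in terms of $d$. By equidistribution we obtain, for $l\in\{1,2\}$ and large $p$,
$$\big|2\pi i\,\E_t\,s(tz)e(-lt\nu/M)+I_l(z)\big|\leq0.001,$$
where
$$I_l(z)=\sum_{r=0}^{d-1}\ \sum_{0<|h|\leq H_0}\frac{R(hp^rz-l\nu)}h.$$
Here the constant and the last sawtooth contribute $o(1)$, since $hzM/(p-1)-l\nu$ has order at least $M/(2py)$ for every $h$. As $4\pi(d-1)/d!<0.003$, it follows from \eqref{agree} that
\begin{equation}\label{close}
|I_l(j')-I_l(\nu)|\leq0.01.
\end{equation}

In each sum $I_l(z)$, at most one of the arguments $hp^rz-l\nu$ has order at most $p^{1/10}$. Otherwise the order of $z$, which is at least $M/y$, would divide a nonzero integer $b(hp^r-h'p^{r'})$ with $1\leq b\leq p^{1/5}$, and this is too small. All the other terms are $o(1)$. Thus $I_l(\nu)=1/l+o(1)$.

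Every term $R(\cdot)/h$ has modulus $1$ or at most $1/2$. So \eqref{close} with $l=1$ shows that for some $r$, either $p^rj'=\nu$, or $-p^rj'-\nu$ has order $2$. In the second case $I_2(j')=-1/2+o(1)$, contrary to \eqref{close}. Hence $j'=p^{r'}\nu$ for some $0\leq r'<d$.

Finally, write $L_\nu=1+c_1u+c_2u^2+\cdots$. The ratio $c_2/c_1^2$ is unchanged by rescaling $u$, so it is fixed by $\sigma_p^{r'}$. Its reduction modulo $\fp$ is the element in (T2). Therefore $r'=0$, and comparing linear coefficients gives $\beta=1$.
\end{proof}

\subsection{A decomposition into independent vectors}
Let
$$Y_a(g)=-\frac1V\sum_{j\text{ good}}\bar\chi_j(a)\sum_{\alpha\in Z(\chi_j)}w(\alpha)g(\alpha/\sqrt p)$$
be the contribution of the good exponents to \eqref{model}.

\begin{pro}\label{decomp}
The law of $Y=(Y_a)_{a\in\F^\times}$ is a mixture of laws of sums $S=\sum_B\xi^B$ of independent mean zero real vectors, indexed by the blocks. Every value of $S$ is a value of $Y$. The variance of $\xi_a^B$ does not depend on $a$, and
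$$\|\xi^B\|_\infty\leq M^{-1/2}p^{o(1)},\qquad|\E S_aS_b-\one_{a=b}|\leq y^{-1+o(1)}.$$
Moreover $\p(X_a=X_b)=0$ for $a\neq b$, so that \eqref{density} holds.
\end{pro}

\begin{proof}
Let $E$ be the field generated by $\sqrt p$ and all the $E_j$, and let $\mathcal A$ be the commutator subgroup of $\operatorname{Gal}(E/K)$. It fixes $\sqrt p$ and the roots of unity in $E$, and it embeds in $\prod_BA_{d-1}$. Two distinct $S_{d-1}$-extensions of $K$ meet in an extension of degree at most $2$. As $A_{d-1}$ is perfect, it follows that $\mathcal A$ maps onto each pair of factors. A subgroup of a finite product of perfect groups with this property is the whole product \cite[Lemma 3.3]{Ri}. Thus $\mathcal A=\prod_B\mathcal A_B$, with $\mathcal A_B\cong A_{d-1}$.

Let $\Gamma_1\leq\Gamma$ be generated by the $\alpha/\sqrt p$ that belong to good exponents. Let $\Gamma_0$ consist of the elements of $\Gamma_1$ that have a positive power in $K$. For $\gamma\in\Gamma_0$, the map $\sigma\mapsto\sigma\gamma/\gamma$ is a homomorphism from the perfect group $\mathcal A$ to the roots of unity. So $\mathcal A$ fixes $\Gamma_0$. We draw two conclusions.

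First, as $(j,\alpha)$ runs over the pairs with $j$ good and $\alpha\in Z(\chi_j)$, \emph{the images of $\alpha/\sqrt p$ in $\Gamma_1/\Gamma_0$ are nontrivial and distinct}. They are nontrivial because $\mathcal A$ moves $\alpha$. If $\alpha'/\alpha=\beta\in\Gamma_0$, then $\sigma\alpha'=\beta\,\sigma\alpha$ for all $\sigma\in\mathcal A$. Since $\mathcal A$ is transitive on both sets of zeros, we get $L_{j'}(u)=L_j(\beta u)$. Lemma \ref{rescale} gives $(j',\alpha')=(j,\alpha)$.

Second, \emph{$\Gamma_1/\Gamma_0$ is the direct sum of the subgroups $\Gamma_B$ generated by the separate blocks}. Indeed, suppose that $\prod_B\gamma_B\in\Gamma_0$, where $\gamma_B$ is a monomial in the $\alpha/\sqrt p$ of the block $B$. The group $\mathcal A_B$ fixes the product and all the other factors, so it fixes $\gamma_B$. Then $\gamma_B^{|\mathcal A_B|}=\prod_{\sigma\in\mathcal A_B}\sigma\gamma_B$ is a monomial in $\sqrt p$ and the numbers $\prod_{\alpha\in Z(\chi_j)}\alpha\in K$. Hence $\gamma_B\in\Gamma_0$.

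Let the $g_B$ be independent Haar random characters of the groups $\Gamma_B$, regarded as characters of $\Gamma_1$ by projection. If $g$ is an independent Haar random character of $\Gamma_1$, then so is $g\prod_Bg_B$. Condition on $g$, and put
$$\xi_a^B=-\frac1V\sum_{j\in B}\bar\chi_j(a)\sum_{\alpha\in Z(\chi_j)}w(\alpha)g(\alpha/\sqrt p)g_B(\alpha/\sqrt p).$$
These vectors are independent, and they are real because $B=-B$. Every character of $\Gamma_1$ extends to $\Gamma$, so each value of their sum is a value of $Y$. Lemma \ref{blocks} gives the bound for $\|\xi^B\|_\infty$. By the first conclusion above, $\E\xi_a^B=0$ and
$$\E\xi_a^B\xi_b^B=\frac1{V^2}\sum_{j\in B}\chi_j(b/a)\sum_{\alpha\in Z(\chi_j)}|w(\alpha)|^2.$$
We have $|w(\alpha)|^2=1+O(p^{-1/2})$, and all but $My^{-1+o(1)}$ exponents are good. Orthogonality of characters now gives the covariance estimate.

Finally, let $a\neq b$. On a connected component of $G$, the function $X_a-X_b$ is a trigonometric polynomial whose frequencies are the $\alpha/\sqrt p$ modulo torsion. At least half of all characters satisfy $\chi(a)\neq\chi(b)$. So the good exponents supply $\gg M$ distinct nontrivial frequencies with nonzero coefficients, while there are only $o(M)$ other terms. The function is therefore nonconstant on every component, and its zero set has measure zero.
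\end{proof}

\section{A probabilistic result on orderings: Proof of Theorem \ref{Prob}}\label{probsec}

Put $P=(n-k)!/n!$ and $\beta=\varepsilon^{-1/4}$. Note that $e^{-\Lambda}\leq\varepsilon P$ and $k\ll\Lambda$. We smooth the event in question using
$$h(x)=\prod_{l=1}^k\pi_{l,l}(x),\qquad\text{where}\quad\pi_{l,a}(x)=\frac{\one_{a\geq l}\,e^{\beta x_a}}{\sum_{b\geq l}e^{\beta x_b}}.$$
Thus $h(x)$ is the probability of drawing $1,\dots,k$ in that order, when sampling without replacement with weights $e^{\beta x_a}$. If $Z$ is a standard normal vector in $\R^n$, then $\E h(Z)=P$ by symmetry.

Let $z=(k,k-1,\dots,1,0,\dots,0)$ and $\Delta=2\varepsilon+2\Lambda/\beta$. If $x$ satisfies the inequalities in the theorem, then $h(x+\Delta z)\geq(1+ne^{-2\Lambda})^{-k}\geq1-\varepsilon$. If it violates one of them, then $h(x-\Delta z)\leq e^{-2\Lambda}\leq\varepsilon P$. So it suffices to prove that
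\begin{equation}\label{goal}
\E h(S+u)=P\big(1+O(\varepsilon^{1/4}\Lambda^3)\big)\qquad\text{for }u=\pm\Delta z.
\end{equation}

The useful feature of $h$ is that its derivatives are bounded in terms of $h$ itself. We have
$$\partial_ah=\beta h\Big(\one_{a\leq k}-\sum_{l\leq k}\pi_{l,a}\Big),\qquad\partial_b\pi_{l,a}=\beta\pi_{l,a}(\one_{a=b}-\pi_{l,b}).$$
Compute $\partial_{abc}h$ by these rules, and let $U_{abc}$ be the result of changing every minus sign to a plus sign. Then $|\partial_{abc}h|\leq U_{abc}$. Since $\sum_a\pi_{l,a}=1$,
\begin{equation}\label{derivs}
\sum_{a,b}|\partial_{ab}h|\ll(k\beta)^2h,\qquad\sum_{a,b,c}U_{abc}\ll(k\beta)^3h.
\end{equation}
Also $k\beta\varepsilon\ll1$. So moving $x$ by at most $\varepsilon$ in each coordinate changes $h(x)$ and $U_{abc}(x)$ by bounded factors.

Take $Z$ independent of the $\xi^B$. For $0\leq t\leq1$ put $W=u+\sqrt t\,S+\sqrt{1-t}\,Z$ and $f(t)=\E h(W)$. Gaussian integration by parts gives, for $0<t<1$,
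$$2f'(t)=\frac1{\sqrt t}\sum_B\sum_a\E\,\xi_a^B\partial_ah(W)-\sum_a\E\,\partial_{aa}h(W).$$
Let $v_B=\max_a\E(\xi_a^B)^2$. Expand $\partial_ah$ about $W^B=W-\sqrt t\,\xi^B$, which is independent of $\xi^B$. As $\E\xi^B=0$ and $\E|\xi_a^B\xi_b^B\xi_c^B|\leq\varepsilon v_B$, Taylor's theorem and \eqref{derivs} give
$$\frac1{\sqrt t}\sum_a\E\,\xi_a^B\partial_ah(W)=\sum_{a,b}\E(\xi_a^B\xi_b^B)\,\E\,\partial_{ab}h(W^B)+O\big(\varepsilon v_B(k\beta)^3f(t)\big).$$
Replacing $W^B$ by $W$ on the right costs an error of the same size. Summing over $B$,
$$2f'(t)=\sum_{a,b}(\E S_aS_b-\one_{a=b})\,\E\,\partial_{ab}h(W)+O\big(\varepsilon(k\beta)^3f(t)\big)\ll\varepsilon^{1/4}k^3f(t).$$
Integrating $f'/f$, we obtain $\E h(S+u)=(1+O(\varepsilon^{1/4}\Lambda^3))\,\E h(Z+u)$.

It remains to remove the shift. We have $\|u\|_2\leq\Delta k^{3/2}\ll\varepsilon^{1/4}\Lambda^{5/2}\ll1$, and
$$\E h(Z+u)=\E\,h(Z)\exp\big(\langle u,Z\rangle-\|u\|_2^2/2\big).$$
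When $|\langle u,Z\rangle|\leq4\|u\|_2\sqrt\Lambda$, the exponential is $1+O(\varepsilon^{1/4}\Lambda^3)$. The complementary event has probability at most $2e^{-8\Lambda}$, and contributes $O(e^{-4\Lambda})=O(\varepsilon P)$ by the Cauchy--Schwarz inequality. This proves \eqref{goal}. \qed

\section{Every list of leaders occurs: Proof of Theorem \ref{Occur}}\label{occursec}

By Lemma \ref{typical} we may assume that $m$ is typical. The densities then exist by Proposition \ref{decomp}. The event in \eqref{density} is an open subset of $G$, so it suffices to show that it is not empty.

Define $z\in\R^{\F^\times}$ by $z_{a_l}=k+1-l$ for $l\leq k$, and $z_a=0$ otherwise. Thus $\|z\|_1\leq k^2\leq y^{1/50}$. Put $\lambda=\sqrt{M/y}$, and take any of the sums $S=\sum_B\xi^B$ in Proposition \ref{decomp}. For large $p$ we have $|\lambda\langle z,\xi^B\rangle|\leq1/2$, so the Riesz product
$$\prod_B\big(1+\lambda\langle z,\xi^B\rangle\big)$$
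is a probability density. Under the new measure the $\xi^B$ are still independent, and $S_a$ has mean
$$\lambda\sum_bz_b\,\E S_aS_b=\lambda(z_a+o(1)).$$
Since $\sum_B\sup\|\xi^B\|_\infty^2\leq p^{o(1)}$, Hoeffding's inequality shows that the probability that some $S_a$ differs from its mean by more than $\lambda/10$ is at most $2M\exp(-\lambda^2p^{-o(1)})<1$.

Hence there is $g\in G$ with $|Y_a(g)-\lambda z_a|\leq\lambda/5$ for all $a$. Estimating the remaining terms of \eqref{model} trivially, we have
$$|X_a(g)-Y_a(g)|\leq\sqrt M\,y^{-1+o(1)}=o(\lambda).$$
So $X_{a_1}(g)>\cdots>X_{a_k}(g)>X_a(g)$ for every other class $a$, as required. \qed

\section{Fairness of the first $k$ places: Proof of Theorem \ref{Fair}}\label{fairsec}

In this section $d\geq11$ is prime. We first bound the contribution of the exponents that are not good. The next two lemmas hold for every irreducible $m$ of degree $d$.

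\begin{lem}\label{rank}
Let $\chi$ have order $Q\geq p^2$, and let $\alpha\in Z(\chi)$. Then the conjugates of $\alpha^2/p$ over $\Q$ generate a multiplicative group of rank $\gg\varphi(Q)^2/Q$.
\end{lem}

\begin{proof}
After conjugating, we may assume that $\chi=\chi_{M/Q}$. Let $K'=\Q(e(1/Q))$ and $D=[K'(\alpha):K']$, and let $\gamma$ be the norm of $\alpha^2/p$ from $K'(\alpha)$ to $K'$. For $t\in(\Z/Q\Z)^\times$ put $F(t)=v(\sigma_t\gamma)/D$. The number $\sigma_t\gamma$ is a product of $D$ factors $\alpha'^2/p$ with $\alpha'\in Z(\chi^t)$. So $|F|\leq1$, and
\begin{equation}\label{extreme}
F(t)=-1\ \text{ if }s(tM/Q)=0,\qquad F(t)=1\ \text{ if }s(-tM/Q)=0.
\end{equation}
The homomorphism $x\mapsto(v(\sigma_tx)/D)_t$ takes the conjugates of $\gamma$ to the multiplicative translates of $F$. Hence the rank in question is at least the dimension of the span of these translates. This dimension is the number $R$ of Dirichlet characters $\psi$ modulo $Q$ with $\sum_tF(t)\psi(t)\neq0$.

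We bound $R$ from below by means of a test function. Let $\kappa=1$ if $\chi$ is odd, and $\kappa=2$ if $\chi$ is even. Fix a smooth function $b\geq0$ on $\R/\Z$ that is positive exactly on $(0,\kappa/d)$, and put
$$W_0(t)=\prod_{r=0}^{d-1}b\Big(\frac{tp^r}Q\Big),\qquad W_1(t)=\prod_{r=0}^{d-1}b\Big(\frac{tp^r}Q+\frac\kappa d\Big),\qquad W=W_1-W_0.$$
If $W_0(t)>0$ then $\sum_r\{tp^r/Q\}<\kappa$. This sum is an integer when $\chi$ is even, so in both cases $s(tM/Q)=0$. Similarly, $W_1(t)>0$ implies $s(-tM/Q)=0$. By \eqref{extreme}, we have $FW\geq W_0$.

Identify $h\in\Z^d$ with the polynomial $h(X)=\sum_rh_rX^r$, and put $A(h)=\prod_r\hat b(h_r)$. These coefficients decay rapidly, and
$$W_0(t)=\sum_hA(h)e\Big(\frac{t\,h(p)}Q\Big),\qquad W(t)=\sum_hA(h)\Big(e\Big(\frac{\kappa h(1)}d\Big)-1\Big)e\Big(\frac{t\,h(p)}Q\Big).$$
Let $\Phi=1+X+\cdots+X^{d-1}$, which is irreducible because $d$ is prime.

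We claim that $\sum_tW_0(t)\gg\varphi(Q)$. If $h\notin\Z\Phi$, the resultant of $h$ and $\Phi$ is nonzero, and so $(h(p),Q)\ll_hp$. As $Q\geq p^2$, each such $h$ contributes $o(1)$ to the mean of $W_0$. By dominated convergence, so do all of them together. The terms with $h\in\Z\Phi$ contribute the mean of $b^{*d}(t\Phi(p)/Q)$, where $b^{*d}$ is the $d$-fold convolution on $\R/\Z$.

If $\chi$ is even, this mean is $b^{*d}(0)>0$. If $\chi$ is odd, it is the mean of $b^{*d}$ over the reduced fractions with some denominator $Q_1\geq2$. That mean is positive for each $Q_1$, because $b^{*d}>0$ on $(0,1)$, and it tends to $\int b^{*d}>0$ as $Q_1\to\infty$. This proves the claim.

Next we bound the transform of $W$. For any $\psi$ modulo $Q$, the modulus of $\sum_t\psi(t)e(at/Q)$ depends only on $\ell=(a,Q)$. By Parseval's identity its square is at most $Q\varphi(Q)/\varphi(Q/\ell)\leq Q\ell$. Only those $h$ with $d\nmid h(1)$ contribute to $W$. They are coprime to $X^d-1$, so $(h(p),Q)$ divides a nonzero resultant of size $O(\|h\|_\infty^d)$. Consequently $\sum_tW(t)\psi(t)\ll\sqrt Q$ for every $\psi$.

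Parseval's identity and the Cauchy--Schwarz inequality now give
$$\varphi(Q)\ll\sum_tF(t)W(t)\ll\frac{\sqrt Q}{\varphi(Q)}\sum_\psi\Big|\sum_tF(t)\psi(t)\Big|\leq\sqrt{QR},$$
which proves the lemma.
\end{proof}

\begin{lem}\label{small}
For large $p$ we have $\p(\max_a|X_a-Y_a|>y^{-1/5})\leq\exp(-y^{1/3})$.
\end{lem}

\begin{proof}
The characters of order less than $p^2$, together with the last term of \eqref{model}, contribute $O(p^4/V)=O(1/p)$ to $X_a$.

Let $Q\mid M$ with $p^2\leq Q<M/y$. The pairs $(\chi,\alpha)$, where $\chi$ has order $Q$ and $\alpha\in Z(\chi)$, form at most $d$ orbits under $\operatorname{Gal}(\overline\Q/\Q)$. An orbit $\mathcal O$ has at most $d\varphi(Q)$ elements, and contributes to $VX_a$ a sum
$$\Sigma=\operatorname{Re}\sum_{(\chi,\alpha)\in\mathcal O}c_{\chi,\alpha}\,g(\alpha/\sqrt p),\qquad c_{\chi,\alpha}\ll1,$$
where multiplicities are absorbed in the coefficients.

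By Lemma \ref{rank} there is $\mathcal S\subset\mathcal O$, with $|\mathcal S|\gg\varphi(Q)^2/Q$, whose numbers $\alpha/\sqrt p$ are multiplicatively independent. The same holds for every conjugate $\sigma\mathcal S$, so the corresponding variables $g(\alpha/\sqrt p)$ are independent and uniform on the circle. For a random $\sigma$, each element of $\mathcal O$ lies in $\sigma\mathcal S$ with probability $|\mathcal S|/|\mathcal O|$. Hence $\Sigma$ is $|\mathcal O|/|\mathcal S|$ times the average of its subsums over the sets $\sigma\mathcal S$. By Jensen's inequality and Hoeffding's lemma,
$$\E e^{\lambda\Sigma}\leq\exp\big(O(\lambda^2|\mathcal O|^2/|\mathcal S|)\big)\leq\exp\big(O(\lambda^2Q)\big)\qquad(\lambda\in\R).$$
As $Q<M/y$, we deduce that $\p(|\Sigma|>Vy^{-1/4})\leq2\exp(-c_1\sqrt y)$ for some $c_1=c_1(d)>0$. A union bound over the $p^{o(1)}$ orbits and the $M$ classes completes the proof.
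\end{proof}

\begin{proof}[Proof of Theorem \ref{Fair}]
Let $m$ be typical, and put $\varepsilon=y^{-1/5}$. Since $k\leq y^{1/100}$ and $n\leq M$, we have $\Lambda\leq y^{1/100+o(1)}$ and $\varepsilon^{1/4}\Lambda^3\leq y^{-1/50+o(1)}$. Each sum $S$ in Proposition \ref{decomp}, restricted to the coordinates $a_1,\dots,a_n$, satisfies the hypotheses of Theorem \ref{Prob}. Averaging over the mixture gives, for either sign,
$$\p\big(Y_{a_l}>Y_{a_{l'}}\pm2\varepsilon\text{ whenever }l\leq k,\ l<l'\leq n\big)=\frac{(n-k)!}{n!}\big(1+O(y^{-1/60})\big).$$
By Lemma \ref{small}, the probability in \eqref{density} lies between these two probabilities, up to an error $\exp(-y^{1/3})$. This error is negligible, because $(n-k)!/n!\geq\exp(-y^{1/100+o(1)})$. As $y^{-1/60}\leq M^{-c}$, the theorem follows.
\end{proof}

\appendix

\section{Proof of Lemma \ref{cheb}}\label{app}

We work over $\overline\F_p$, with variables $x_r$ indexed by $r\in\Z/d\Z$. For $1\leq j<p$ put
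$$P_{j,r}(u)=P_j(u;x_r,x_{r+1},\dots,x_{r+d-1}).$$
We first show that any collection of these polynomials has as its Galois group over $\overline\F_p(x_0,\dots,x_{d-1})$ the full product of the groups $S_{d-1}$.

For fixed $r$, we may use $x_r$ and $c_l=\prod_{s=1}^l(x_r-x_{r+s})^{-1}$, for $1\leq l<d$, as birational coordinates. Then $P_{j,r}=1+\sum_lc_l^ju^l$. This is the generic polynomial after an abelian base change, so its Galois group contains $A_{d-1}$. Let $D$ be the discriminant hypersurface of $1+\sum_lc_lu^l$ in the torus with coordinates $c_l$. It is reduced and irreducible, and its generic point corresponds to a polynomial with exactly one double root. The discriminant of $P_{j,r}$ defines the inverse image $D_{j,r}$ of $D$ under the $j$-th power map. This is reduced, because that map is \'etale.

\smallskip
\emph{The hypersurface $D_{j,r}$ is irreducible.} Using the double root $u_0$, we parametrise $D$ birationally by $c_l=w_l/(w_0u_0^l)$, where $(w_0:\cdots:w_{d-1})$ lies in the projective space $\sum_lw_l=\sum_llw_l=0$. The hyperplanes $w_l=0$ of this space are distinct. So, for $l\geq1$, the function $c_l$ has order one along $w_l=0$, and the other $c_{l'}$ have order zero there. By Kummer theory, adjoining $j$-th roots of all the $c_l$ to the function field of $D$ gives an extension of degree $j^{d-1}$. This proves irreducibility.

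\smallskip
\emph{The hypersurfaces $D_{j,r}$ are distinct.} They are invariant under translation and scaling of the vector $x$. We may therefore take their closures $\overline D_{j,r}$ in the projective space of nonconstant vectors modulo these operations. For each $r$, the differences $x_r-x_{r+s}$, $1\leq s<d$, are homogeneous coordinates on this space. In these coordinates, $\overline D_{j,r}$ is the inverse image of $\overline D_{1,r}$ under the $j$-th power map. Its degree is thus $j\deg\overline D_{1,0}$, which determines $j$.

Let $z_r$ be the point with $x_r=1$ and all other $x_l=0$. It is not on $\overline D_{j,r}$, since $1+u+\cdots+u^{d-1}$ is separable. In particular, $\overline D_{j,r}$ is none of the hyperplanes $x_a=x_b$. On the other hand, $z_{r+s}\in\overline D_{j,r}$ for $3\leq s<d$. To see this, consider
$$(1-u)^{s-1}+\epsilon(1-u)^{d-1}=\sum_lc_l(\epsilon)u^l,$$
which has a multiple root. The corresponding point of $\overline D_{1,r}$ has coordinates $c_{l-1}(\epsilon)/c_l(\epsilon)$. Only the $s$-th coordinate has a pole at $\epsilon=0$. So $\overline D_{1,r}$ contains the $s$-th coordinate vertex. This vertex is $z_{r+s}$, and it is fixed by the $j$-th power map. For $r\neq r'$, one of $\pm(r'-r)$ is congruent to such an $s$. Hence $\overline D_{j,r}\neq\overline D_{j,r'}$.

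\smallskip
It follows that inertia along $D_{j,r}$ acts as a transposition on the roots of $P_{j,r}$, and trivially on the roots of all the other polynomials. Its conjugates generate the factor $S_{d-1}$ belonging to $(j,r)$. So the Galois group is the full product.

Now fix distinct $j,j'\leq J$. Let $\mathcal V$ be the affine variety whose points consist of distinct $x_0,\dots,x_{d-1}$ together with an ordering $(u_{\iota,r,l})_l$ of the roots of each $P_{\iota,r}$, for $\iota\in\{j,j'\}$ and $r\in\Z/d\Z$. We require the roots of each polynomial to be distinct. The conditions of distinctness are imposed by one further coordinate, which inverts the product of the relevant differences over ordered pairs. By what we have proved, $\mathcal V$ is absolutely irreducible of dimension $d$. By B\'ezout's inequality its degree is $\Delta\leq(2J)^{O(1)}$.

Choose permutations $\pi_j,\pi_{j'}$ of cycle types $\lambda,\lambda'$, and count the points of $\mathcal V$ with
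$$x_r^p=x_{r+1},\qquad u_{\iota,r,l}^p=u_{\iota,r+1,l}\quad(0\leq r<d-1),\qquad u_{\iota,d-1,l}^p=u_{\iota,0,\pi_\iota(l)}.$$
At such a point, $\theta=x_0$ has degree $d$, and $P_j^\theta,P_{j'}^\theta$ have types $\lambda,\lambda'$. Conversely, each such $\theta$ gives exactly $1/(\kappa(\lambda)\kappa(\lambda'))$ points, this being the product of the orders of the two centralisers.

The displayed equations say that Frobenius acts by a permutation of the coordinates that preserves $\mathcal V$. By Hilbert's Theorem 90, a linear change of coordinates turns their solutions into the $\F_p$-points of an absolutely irreducible affine variety over $\F_p$, of dimension $d$ and degree $\Delta$. By the explicit Lang--Weil estimate of Cafure and Matera \cite[Theorem 7.1]{CM}, if $p>2(d+1)\Delta^2$ then the number of these points differs from $p^d$ by at most
$$(\Delta-1)(\Delta-2)p^{d-1/2}+5\Delta^{13/3}p^{d-1}.$$
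This is $O(p^{d-1/4})$ if $J=p^{2\eta}$ and $\eta$ is small enough in terms of $d$. Since $p^d+O(p^{d/2})$ elements of $\F$ have degree $d$, the lemma follows. \qed

\begin{thebibliography}{99}

\bibitem{BDKL} A. Bailleul, L. Devin, D. Keliher and W. Li, \emph{Exceptional biases in counting primes over function fields}. arXiv:2302.13665.

\bibitem{BJLLS} G. Bates, R. Jesubalan, S. Lee, J. Lu and H. Shim, \emph{Ties in function field prime races}. arXiv:2603.21005.

\bibitem{Bo} J. Bourgain, \emph{Exponential sum estimates over subgroups of $\Z_q^*$, $q$ arbitrary}. J. Anal. Math. \textbf{97} (2005), 317--355.

\bibitem{CM} A. Cafure and G. Matera, \emph{Improved explicit estimates on the number of solutions of equations over a finite field}. Finite Fields Appl. \textbf{12} (2006), 155--185.

\bibitem{Cha} B. Cha, \emph{Chebyshev's bias in function fields}. Compos. Math. \textbf{144} (2008), 1351--1374.

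\bibitem{CFJ} B. Cha, D. Fiorilli and F. Jouve, \emph{Independence of the zeros of elliptic curve $L$-functions over function fields}. arXiv:1502.05294.

\bibitem{Ch} S. Chatterjee, \emph{An error bound in the Sudakov--Fernique inequality}. arXiv:math/0510424.

\bibitem{CCK} V. Chernozhukov, D. Chetverikov and K. Kato, \emph{Gaussian approximations and multiplier bootstrap for maxima of sums of high-dimensional random vectors}. Ann. Statist. \textbf{41} (2013), 2786--2819.

\bibitem{DM} L. Devin and X. Meng, \emph{Chebyshev's bias for products of irreducible polynomials}. arXiv:1809.09662.

\bibitem{DKZ} T. Dupuy, K. S. Kedlaya and D. Zureick-Brown, \emph{Angle ranks of abelian varieties}. Math. Ann. \textbf{389} (2024), 169--185.

\bibitem{FHL} K. Ford, A. J. Harper and Y. Lamzouri, \emph{Extreme biases in prime number races with many contestants}. Math. Ann. \textbf{374} (2019), 517--551.

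\bibitem{Go} D. Goss, \emph{Basic Structures of Function Field Arithmetic}. Springer, 1996.

\bibitem{HL} A. J. Harper and Y. Lamzouri, \emph{Orderings of weakly correlated random variables, and prime number races with many contestants}. Probab. Theory Related Fields \textbf{170} (2018), 961--1010.

\bibitem{Ka} J. Kaczorowski, \emph{A contribution to the Shanks--R\'enyi race problem}. Quart. J. Math. Oxford Ser. (2) \textbf{44} (1993), 451--458.

\bibitem{KT} S. Knapowski and P. Tur\'an, \emph{Comparative prime-number theory. I}. Acta Math. Acad. Sci. Hungar. \textbf{13} (1962), 299--314.

\bibitem{Ko} E. Kowalski, \emph{The large sieve, monodromy and zeta functions of algebraic curves, II: independence of the zeros}. arXiv:0807.2118.

\bibitem{Liu} B. Liu, \emph{On a complete written proof of the Generalized Riemann Hypothesis for Dirichlet $L$-functions}. arXiv:2611.38136.

\bibitem{PG} C. Perret-Gentil, \emph{Roots of $L$-functions of characters over function fields, generic linear independence and biases}. arXiv:1903.05491.

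\bibitem{Ri} K. A. Ribet, \emph{On $l$-adic representations attached to modular forms}. Invent. Math. \textbf{28} (1975), 245--275.

\bibitem{Ro} M. Rosen, \emph{Number Theory in Function Fields}. Springer, 2002.

\bibitem{RS} M. Rubinstein and P. Sarnak, \emph{Chebyshev's bias}. Experiment. Math. \textbf{3} (1994), 173--197.

\bibitem{Se} Y. Sedrati, \emph{Inequities in the Shanks--R\'enyi prime number race over function fields}. arXiv:2110.06669.

\bibitem{Th} D. S. Thakur, \emph{Function Field Arithmetic}. World Scientific, 2004.

\bibitem{Un} T. Untrau, \emph{Equidistribution of exponential sums indexed by a subgroup of fixed cardinality}. arXiv:2112.05441.

\bibitem{Wa} L. C. Washington, \emph{Introduction to Cyclotomic Fields}. Second edition, Springer, 1997.

\end{thebibliography}
\end{document}
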